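\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}
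\newcommand{\CIc}{\mathcal C^\infty_{\rm c}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title[Nonlinear waves and stable trapping]{Nonlinear instability of waves on asymptotically flat spacetimes with stable trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable trapping of light causes a nonlinear instability. We consider the defocusing cubic wave equation on any static, spherically symmetric, asymptotically flat spacetime with a stable light ring, subject to an explicit generic nondegeneracy condition. These spacetimes are mode stable, and all linear waves on them decay locally with all derivatives.

We construct initial data which are arbitrarily small in every Sobolev norm, and whose solutions become arbitrarily large near the light ring in one fixed Sobolev norm. We then show that Baire generic smooth solutions, small or large, do not decay: either this Sobolev norm is unbounded in time, or a positive amount of energy remains in a compact set forever. The mechanism is a cascade of frequency doublings along the light ring, each catalyzed by a weak wave of bounded frequency.
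\end{abstract}

\maketitle

\section{Introduction}
\label{SI}

We study the late time behavior of real-valued solutions of the defocusing cubic wave equation
\begin{equation}
\label{EqNLW}
  \Box_g u+u^3=0,\qquad \Box_g=-|g|^{-1/2}\pa_\mu|g|^{1/2}g^{\mu\nu}\pa_\nu,
\end{equation}
on asymptotically flat spacetimes with stably trapped null-geodesics.

The decay theory for waves on asymptotically flat spacetimes, in the general form given by Hintz \cite{HintzI,HintzII}, makes two assumptions on the stationary background:
\begin{itemize}
\item a spectral one, namely mode stability together with a condition at zero energy;
\item a dynamical one, namely that trapping is absent or normally hyperbolic.
\end{itemize}
Under these assumptions, decay survives time-dependent perturbations and small nonlinearities. For the linear equation on a static background, the dynamical assumption only affects the \emph{rate} of decay. It is a basic question whether the same is true for nonlinear equations. The expected answer is negative when the trapping is stable \cite{Keir,CCMOP}, and this expectation underlies a standard argument against ultracompact stars as alternatives to black holes. We confirm it for~\eqref{EqNLW}.

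\subsection{Main result; overview}
\label{SsIMain}

On $\R_t\times\R^3_x$, with polar coordinates $(r,\theta,\varphi)$ and with $\slashed g$ the round metric on $\Sph^2$, we consider
\begin{equation}
\label{EqMetric}
  g=N(r)^2(-\dd t^2+\dd r^2)+R(r)^2\slashed g.
\end{equation}
Here $N$ and $R/r$ are smooth, even, positive functions which agree at $r=0$, and $N-1$ and $R/r-1$ are symbols of some negative order as $r\to\infty$. This includes smooth static stars with a Schwarzschild exterior. The radial motion of null-geodesics is governed by the potential
\[
  W:=N^2/R^2,
\]
which tends to $\infty$ as $r\to 0$ and to $0$ as $r\to\infty$. Its local minima correspond to stable trapping.

\begin{definition}[Nondegenerate stable light ring]
\label{DefRing}
We call the circle $\{r=r_0,\ \theta=\frac\pi2\}$ a \emph{nondegenerate stable light ring} if the following conditions hold.
\begin{enumerate}
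\item\label{ItWell} (Potential well.) We have $W'(r_0)=0<W''(r_0)$, and there is $r_1>r_0$ so that $W>W(r_0)$ on $(0,r_1)\setminus\{r_0\}$ and $W\leq W(r_0)$ on $[r_1,\infty)$.
\item\label{ItFreq} (Orbital and radial frequencies.) Neither of the numbers $\Omega:=W(r_0)^{1/2}$ and $\kappa:=(W''(r_0)/2W(r_0))^{1/2}$ is an integer multiple of the other.
\item\label{ItDisp} (Dispersion.) The following number is nonzero:
\[
  \fc:=\frac1{2\Omega}\Bigl(\frac{R''}{R}+\frac{W''''}{16W''}-\frac{11(W''')^2}{144(W'')^2}-\frac{\Omega^2+\kappa^2}{4}\Bigr)\Big|_{r=r_0}.
\]
\end{enumerate}
\end{definition}

Such a light ring exists for an open and dense set of the metrics~\eqref{EqMetric} for which $W$ is not monotone. Indeed, if $W$ is a Morse function with distinct critical values, then its lowest local minimum satisfies~\eqref{ItWell}. Conditions~\eqref{ItFreq} and \eqref{ItDisp} are open, and can be arranged by small changes of $N$ near $r_0$.

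We take initial data $\bu=(u_0,u_1)=u[0]$, where $u[t]:=(u(t),\pa_t u(t))$, in the Fr\'echet space $\cD$ of real-valued pairs for which all of the norms
\[
  \|\bu\|_n:=\|u_0\|_{H^{n+1}(\R^3)}+\|u_1\|_{H^n(\R^3)}+\|u_1\|_{\dot H^{-1}(\R^3)},\qquad n\in\N,
\]
are finite. Equation~\eqref{EqNLW} is defocusing and energy-subcritical. Thus these data have global smooth solutions, which on compact time intervals depend continuously on $\bu$ in every Sobolev norm. With $\dd\mu=R^2\,\dd r\,\dd\slashed g$, the local energy is
\[
  E_\varrho(t):=\int_{r\leq\varrho}\frac12\bigl(|\pa_t u|^2+|\pa_r u|^2+W|\nabla_{\Sph^2}u|^2\bigr)+\frac14N^2u^4\,\dd\mu,
\]
and the total energy $E_\infty$ is conserved.

\begin{thm}[Nonlinear instability]
\label{ThmMain}
There is an absolute constant $s_0\in\N$ with the following property. Let $g$ be a metric of the form~\eqref{EqMetric} with a nondegenerate stable light ring, and let $\cU\subset\R^3$ be a bounded open neighborhood of the ring.
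\begin{enumerate}
\item\label{ItExplosion}{\rm (Norm explosion for small data.)} For every $n\in\N$, there exist arbitrarily small $\delta>0$ and compactly supported data with $\|\bu\|_n\leq\delta$ so that the solution of~\eqref{EqNLW} satisfies
\[
  \|u(t)\|_{H^{s_0}(\cU)}\geq\delta^{-1}\quad\text{for some}\ t\in(0,\delta^{-s_0}].
\]
\item\label{ItGeneric}{\rm (Generic solutions do not decay.)} For all data in a dense $G_\delta$ subset of $\cD$, the solution of~\eqref{EqNLW} satisfies
\[
  \limsup_{t\to\infty}\|u(t)\|_{H^{s_0}(\cU)}=\infty\qquad\text{or}\qquad \liminf_{t\to\infty}E_\varrho(t)>0\ \text{for some}\ \varrho<\infty.
\]
In particular, the data for which $u[t]\to 0$ in $H^{s_0}_{\rm loc}\times L^2_{\rm loc}$ form a meager subset of $\cD$.
\end{enumerate}
\end{thm}

In part~\eqref{ItExplosion}, the order $n$ may be much larger than $s_0$. Thus no loss of derivatives restores the stability of the zero solution.

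\begin{rmk}[Both the nonlinearity and the trapping are needed]
\label{RmkCompare}
On the spacetimes~\eqref{EqMetric}, every solution of the \emph{linear} equation $\Box_g u=0$ with data in $\cD$ is bounded in all Sobolev norms. It also tends to zero in $\mathcal C^\infty_{\rm loc}$, since the spatial operator has absolutely continuous spectrum by~\eqref{EqLAP} below. On Minkowski space, both statements hold for all solutions of~\eqref{EqNLW} with data in a neighborhood of $0$ in $\cD$, by small data scattering \cite{LindbladSogge} and persistence of regularity.
\end{rmk}

The theorem has the following limitations.
\begin{itemize}
\item The topology of $\cD$ has no spatial weights. Our data are long, weak trains of incoming waves, and their supports grow as $\delta\to 0$. We prove nothing about data supported in a fixed ball.
\item We do not decide which alternative in part~\eqref{ItGeneric} occurs.
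\item The exponent $s_0$ is large, and we make no attempt to optimize it.
\item We treat the scalar equation~\eqref{EqNLW}, not the Einstein equations.
\end{itemize}

\subsection{Prior literature on stable trapping}
\label{SsILit}

In the absence of trapping, decay on non-stationary backgrounds was deduced from spectral assumptions by Metcalfe--Sterbenz--Tataru \cite{MST} and Hintz \cite{HintzI}. Normally hyperbolic trapping is compatible with nonlinear stability. See Dafermos--Holzegel--Rodnianski--Taylor \cite{DHRT} and Hintz \cite{HintzII} for nonlinear waves (the latter includes the cubic equation on subextremal Kerr), and Hintz \cite{HintzKerr} and Szeftel \cite{Szeftel} for the Einstein equations.

With arbitrary trapping, linear waves decay logarithmically by results of Burq \cite{Burq} and Moschidis \cite{Moschidis}. Stable trapping produces exponentially long-lived waves, as shown by Ralston \cite{Ralston}. Holzegel--Smulevici \cite{HolzegelSmulevici} and Keir \cite{Keir} proved that the logarithmic rate is sharp on Kerr--AdS spacetimes and on ultracompact stars, respectively. This led to the conjecture that such stars are nonlinearly unstable \cite{Keir,CCMOP}. Cunha--Berti--Herdeiro \cite{CBH} showed that stable light rings are a general feature of horizonless ultracompact objects. Equation~\eqref{EqNLW}, on a background of the form~\eqref{EqMetric}, was proposed as a model problem by Benomio--C\'ardenas-Avenda\~no--Pretorius--Sullivan \cite{BCPS}. They numerically observed a transfer of energy to high angular frequencies, accompanied by the growth of higher derivatives.

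The closest rigorous result is due to Kehle--Moschidis \cite{KehleMoschidis}. They prove inflation of higher Sobolev norms for a quasilinear cubic equation on Schwarzschild--AdS spacetimes of generic mass, with reflecting boundary conditions, by exploiting resonances among stably trapped modes. Theorem~\ref{ThmMain} concerns a semilinear equation on spacetimes from which radiation can escape to infinity, and it gives information about generic solutions as $t\to\infty$. To our knowledge, it is the first proof of a turbulent instability caused by stable trapping in the asymptotically flat setting.

Several ideas in the proof come from elsewhere. Approximating a PDE by a finite chain of resonant interactions is the method of Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. The passage from finite growth to generic behavior by Baire's theorem was used by Hani \cite{Hani} and G\'erard--Grellier \cite{GerardGrellier}. Nonlinear resonances between discrete modes and the continuous spectrum are central to the work of Sigal \cite{Sigal} and Soffer--Weinstein \cite{SofferWeinstein}, where they cause damping. A single step of our cascade is described by the second harmonic generation equations of nonlinear optics \cite{ABDP}.

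\subsection{The cascade}
\label{SsIIdea}

The lowest quasimode with angular dependence $e^{ik\varphi}$ which travels along the light ring has frequency
\[
  \omega(k)=\Omega k+\nu+\fc k^{-1}+\cO(k^{-2}),\qquad \nu:=\tfrac12(\Omega+\kappa).
\]
Since $\fc\neq 0$, these quasimodes have no nontrivial four-wave resonances among themselves. However,
\[
  2\omega(k)-\omega(2k)=\nu+\cO(k^{-1})
\]
stays bounded as $k\to\infty$. Waves with this frequency are not trapped, and so they can be sent in from infinity. Such a wave, which we call a \emph{pump}, is exactly in resonance with the modes $k$ and $2k$, and it transfers energy from the former to the latter. Because the pump frequency lies in the continuous spectrum, no arithmetic coincidence between trapped frequencies is needed. Because it is bounded, the higher Sobolev norms of the pump are comparable to its energy norm, however large $k$ is. The energy of the pump can in turn be made small by making the transfer slow.

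We first fill one mode $m$ to amplitude $\eps$ by tunneling, where $m\sim\log(1/\eps)$. We then apply one pump after another to reach the mode $M=2^Jm$, which is a small power of $1/\eps$. This takes a time $\eps^{-2}M^C$, which is too long for Gr\"onwall's inequality. Two observations overcome this.
\begin{enumerate}
\item We measure the error in the norm corresponding to $\dot H^{1/2}\times\dot H^{-1/2}$. In the linearized equation, this norm changes only through the creation of \emph{pairs} of waves, and pair creation is essentially nonresonant because of the dispersion $\fc\neq0$. We therefore need no information about the many other near-resonances in the trapped spectrum.
\item The nonlinearity shifts the frequencies of the modes. We lock the phases of the pumps to those of the true solution by means of Schauder's fixed point theorem. Each doubling then amplifies errors only by a bounded factor.
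\end{enumerate}
Since the whole construction comes in from past null infinity, it can be added to any solution which disperses. This gives part~\eqref{ItGeneric} of the theorem.

\subsection{Outline}

In \S\ref{SSetup} we fix the functional setting and prove two linear estimates which do not involve trapping. In \S\ref{SSt} we analyze the spectral projections of the spatial operator near the light ring. The incoming waves are defined in \S\ref{SIn}, and the cascade is proved in \S\ref{SNl}; see Proposition~\ref{PropCascade}. Theorem~\ref{ThmMain} is deduced in \S\ref{SPf}.

\section{Analytic setup}
\label{SSetup}

Let $\slashed\Delta\geq 0$ be the Laplacian on $\Sph^2$. Equation~\eqref{EqNLW} reads
\[
  Pu+N^2u^3=0,\qquad P=\pa_t^2+H,\qquad H=-R^{-2}\pa_rR^2\pa_r+W\slashed\Delta.
\]
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product (linear in the first argument) of $L^2=L^2(\R^3,\dd\mu)$. On this space, $H$ is self-adjoint, and its quadratic form is comparable to the Euclidean Dirichlet form. We set
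\[
  A=H^{1/2},\qquad B=(2A)^{-1/2},\qquad \|f\|_X=\|f\|+\|A^{1/2}f\|.
\]
The \emph{spectral support} of a function always refers to $A$. The Sobolev inequality $\|f\|_{L^6}\lesssim\|Af\|$, interpolation, and duality give
\begin{equation}
\label{EqSob}
  \|Bf\|_{L^3}\lesssim\|f\|,\qquad \|Bf\|_{L^3\cap L^6}\lesssim\|f\|_X,\qquad \|BF\|_X\lesssim\|F\|_{L^{3/2}\cap L^2}.
\end{equation}
By H\"older's inequality, a product of three elements of $L^3\cap L^6$ lies in $L^{3/2}\cap L^2$.

\subsection{Bounded frequencies}

The operator $H$ is a smooth long range perturbation of the Euclidean Laplacian in divergence form. We use the limiting absorption principle down to zero energy: for every $C_0$,
\begin{equation}
\label{EqLAP}
  \sup_{z\notin\R,\ |z|\leq C_0}\bigl\|\la r\ra^{-2}(H-z)^{-1}\la r\ra^{-2}\bigr\|<\infty.
\end{equation}
For $z$ near $0$, see \cite{BonyHafner,Bouclet}. Away from $0$ this is classical, since $H$ has no positive eigenvalues by separation of variables. No assumption on trapping is involved.

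\begin{lemma}[Narrow spectral windows]
\label{LemmaLow}
For intervals $\cJ\subset[0,C_0]$, we have $\|\la r\ra^{-1}B1_\cJ(A)\|\lesssim|\cJ|^{1/8}$.
\end{lemma}
\begin{proof}
Stone's formula and~\eqref{EqLAP} give $\|\la r\ra^{-2}1_\cJ(A)\|\lesssim|\cJ|^{1/2}$. By Cauchy--Schwarz, $\|\la r\ra^{-1}1_\cJ(A)\|\lesssim|\cJ|^{1/4}$. Thus the part of $\cJ$ above $\tau:=|\cJ|^{1/4}$ contributes $\lesssim\tau^{-1/2}|\cJ|^{1/4}$. The part below $\tau$ contributes $\lesssim\tau^{1/2}$ by Hardy's inequality $\|r^{-1}f\|\lesssim\|Af\|$.
\end{proof}

\subsection{Estimates between two incoming light cones}

For $L\geq 1$ and $t_0\leq t_1\leq 0$, let
\[
  \cS=\cS[t_0,t_1]=\{t_0\leq t\leq t_1,\ L\leq t+r\leq 5L\}.
\]
We denote its time slices by $\cS_t$, and we write $L^pL^q$ for the mixed norms over $\cS$.

\begin{lemma}[$L^3L^6$ estimates]
\label{LemmaStrip}
The following estimates are uniform in $t_0$ and $t_1$.
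\begin{enumerate}
\item\label{ItStripLin} If $v$ is smooth and vanishes for $t+r\leq L$, then, uniformly also in $L$,
\[
  \sup_t\|\pa v\|_{L^2(\cS_t)}+L^{-1/3}\|v\|_{L^3L^6}\lesssim\|\pa v\|_{L^2(\cS_{t_0})}+\|Pv\|_{L^1L^2}.
\]
\item\label{ItStripNl} If $u$ solves~\eqref{EqNLW} with $u[t_0]\in\cD$, then $\|u\|_{L^3L^6}\leq C(L,E_\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $f$ on $\cS_t$, let $Y=\|f\|_{L^6}^3$, $Q=\|f\|_{L^4}^4$, and $Z=\|r^{-1}\nabla_{\Sph^2}f\|_{L^2}^2+\|r^{-1}f\|_{L^2}^2$. Applying the embedding $W^{1,1}\subset L^2$ to $f^3$ on each sphere $\{|x|=r\}$, we get
\[
  Y^2\lesssim Z\sup_r\int_{|x|=r}f^4\lesssim Z\bigl(Y\|\pa_r f\|_{L^2}+L^{-1}Q\bigr).
\]
The term with $Q$ can be omitted if $f$ vanishes at the inner boundary of $\cS_t$. Therefore,
\begin{equation}
\label{EqAniso}
  Y\lesssim\|\pa_r f\|_{L^2}Z+(QZ/L)^{1/2},
\end{equation}
with the same proviso.

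In part~\eqref{ItStripLin}, call the right hand side $\cE$. The energy identity in the regions $t+r\leq\tau$, $\tau\in[L,5L]$, bounds both $\|\pa v\|_{L^2(\cS_t)}^2$ and the integral of $|r^{-1}\nabla_{\Sph^2}v|^2$ over the cone $t+r=\tau$ by $C\cE^2$. Moreover, $\|v\|_{L^2(\cS_t)}\lesssim L\cE$, and $r\geq L+|t|$ on $\cS_t$. Thus $\int Z\,\dd t\lesssim L\cE^2$, and~\eqref{EqAniso} gives the claim.

In part~\eqref{ItStripNl}, the energy flux through each such cone is at most $E_\infty$. It controls the integrals of $u^4$, $|r^{-1}\nabla_{\Sph^2}u|^2$, and $|(\pa_t-\pa_r)u|^2$ over the cone. We control $r^{-2}u^2$ by applying $\int_a^b f^2\,\dd r\leq 2bf(b)^2+4\int_a^b r^2f'^2\,\dd r$ along the generators, together with $r\int_{\Sph^2}u(t_0)^2\,\dd\slashed g\lesssim E_\infty$. Thus $\int(Q+Z)\,\dd t\lesssim LE_\infty$, and we conclude by~\eqref{EqAniso}.
\end{proof}

\section{Analysis of the stationary operator}
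\label{SSt}

On spherical harmonics of degree $\ell$, the operator $RHR^{-1}$ equals
\[
  H_\ell=-\pa_r^2+\ell(\ell+1)W+R''/R.
\]
We define the Agmon distance from $r_0$ and the width of the barrier by
\[
  d(r)=\Bigl|\int_{r_0}^r(W-\Omega^2)_+^{1/2}\,\dd r'\Bigr|,\qquad S=d(r_1).
\]
Thus $d=S$ on $[r_1,\infty)$, and $d\to\infty$ as $r\to 0$. Fix $r_-<r_0<r_+<r_1$ with $d(r_-)=3S$ and $d(r_+)=0.999S$, and put $I=[r_-,r_+]$.

\subsection{Quasimodes}
\label{SsQuasi}

Let $\omega_{\ell,0}^2<\omega_{\ell,1}^2<\cdots$ be the Dirichlet eigenvalues of $H_\ell$ on $I$. Write $\omega(\ell)=\omega_{\ell,0}$, and let $\psi_\ell\geq 0$ be the normalized ground state. With $h=(\ell(\ell+1))^{-1/2}$, the operator $h^2H_\ell$ is a semiclassical Schr\"odinger operator with a single nondegenerate well in $I$. We use the following standard facts about such operators as $\ell\to\infty$; see \cite{Simon,HelfferSjostrand} and \cite[Chapters~3, 4, and 6]{DimassiSjostrand}.
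\begin{itemize}
\item (Harmonic approximation.) For each fixed $n$,
\begin{equation}
\label{EqLevels}
  \omega_{\ell,n}=\Omega\ell+\nu+\kappa n+o(1).
\end{equation}
Moreover, $\ell^{-1/4}\psi_\ell(r_0+\ell^{-1/2}y)$ converges in $L^2(\R_y)$ to a positive Gaussian.
\item (Asymptotic expansion.) The lowest eigenvalue has a full expansion in powers of $h$. Second order perturbation theory for the harmonic oscillator identifies its first terms, and gives
\begin{equation}
\label{EqExp}
  \omega(\ell)=\Omega\ell+\nu+\fc\ell^{-1}+\fc_2\ell^{-2}+\fc_3\ell^{-3}+\cO(\ell^{-4})
\end{equation}
for some $\fc_2,\fc_3\in\R$, with $\fc$ as in Definition~\ref{DefRing}.
\item (Agmon estimate.) For all $\eta>0$,
\begin{equation}
\label{EqAgmon}
  |\psi_\ell(r)|+|\psi_\ell'(r)|\leq C_\eta e^{-\ell(d(r)-\eta)}.
\end{equation}
\end{itemize}

Fix $\chi\in\CIc((r_-,r_+);[0,1])$ which equals $1$ from the point $r<r_0$ where $d=2S$ to the point $r>r_0$ where $d=0.998S$. Let $Y_\ell$ be the normalized positive multiple of $(e^{i\varphi}\sin\theta)^\ell$. We define
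\[
  q_\ell:=R^{-1}\chi\psi_\ell Y_\ell,\qquad q_{-\ell}:=\ol{q_\ell}.
\]
Then $\|q_\ell\|=1+\cO(e^{-S\ell})$, and $\|q_\ell\|_{L^\infty}^2\lesssim\ell^{3/2}$ since $\|\psi_\ell'\|_{L^2}\lesssim\ell$. For large $\ell$, the estimate~\eqref{EqAgmon} gives
\begin{equation}
\label{EqQuasi}
  (H-\omega(\ell)^2)q_\ell=R^{-1}(f_\ell^-+f_\ell^+)Y_\ell,\qquad |f_\ell^-|\leq e^{-1.9S\ell},\quad |f_\ell^+|\leq e^{-0.997S\ell},
\end{equation}
where $f_\ell^\pm$ is supported in $\supp\chi'\cap\{\pm(r-r_0)>0\}$.

\begin{lemma}[Growth across the barrier]
\label{LemmaGrowth}
Let $\eta>0$, and let $\ell$ be large. If $(H_\ell-\omega(\ell)^2)G=0$, then for $r'\in I$ and $r\geq r'$,
\[
  |G(r)|+|G'(r)|\leq C_\eta\exp\Bigl(\ell\eta+\ell\int_{r'}^r(W-\Omega^2)_+^{1/2}\Bigr)\bigl(|G(r')|+|G'(r')|\bigr).
\]
\end{lemma}
\begin{proof}
Write the equation as $G''=QG$, and put $w=W-\Omega^2$. Fix $r_2$ with $W\leq\Omega^2/2$ on $[r_2,\infty)$. On $[r_-,r_2]$, we have $Q=\ell^2w+\cO(\ell)$. Let $a=(w^2+\eta^4)^{1/4}$ and $\cE=|G'|^2+\ell^2a^2|G|^2$. Then
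\[
  \cE'\leq\bigl(\ell(w+a^2)/a+C_\eta\bigr)\cE\leq\bigl(2\ell w_+^{1/2}+\ell\eta+C_\eta\bigr)\cE.
\]
On $[r_2,\infty)$, we have $-Q\sim\ell^2$. There, the logarithmic derivative of $|G'|^2-Q|G|^2$ is bounded by $|Q'/Q|$, whose integral is bounded uniformly in $\ell$. The claim follows after decreasing $\eta$.
\end{proof}

\subsection{Spectral projections near the light ring}

For $k\in\Z$, let $L^2_k\subset L^2$ be the space of functions with \emph{angular number} $k$, meaning $\pa_\varphi f=ikf$, which are even under $\theta\mapsto\pi-\theta$. Only the degrees $\ell\in|k|+2\N_0$ occur in $L^2_k$. Put
\[
  \mathcal B=\{\nu+2\Omega i+\kappa n\colon i,n\in\N_0\}.
\]
We have $3\nu\notin\mathcal B$. Indeed, $\Omega+\kappa=2\Omega i+\kappa n$ forces $i=0$ or $n=0$, and both are excluded by Definition~\ref{DefRing}\eqref{ItFreq}. Fix $\delta_1\in(0,\nu)$ so that $3\delta_1$ is less than the distance from $3\nu$ to $\mathcal B$, and less than the distance from $\nu$ to $\mathcal B\setminus\{\nu\}$. Fix also a smooth cutoff $\chi_1(r)\in[0,1]$ which equals $1$ for $d\leq 0.49S$ and $0$ for $d\geq 0.51S$.

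\begin{lemma}[Localization]
\label{LemmaLoc}
Let $|k|$ be large, and let $f\in L^2_k$.
\begin{enumerate}
\item\label{ItLoc1} If $f$ has spectral support in $[0,\Omega|k|+\nu+\delta_1]$, then $\|\chi_1f-\la f,q_k\ra q_k\|\leq e^{-S|k|/6}\|f\|$.
\item\label{ItLoc2} If $f$ has spectral support within distance $\delta_1$ of $\Omega|k|+3\nu$, then $\|\chi_1f\|\leq e^{-S|k|/6}\|f\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
By conjugation, we may assume $k>0$. Let $\cJ$ be the interval in question, and let $\Pi$ be the restriction of $1_\cJ(A)$ to $L^2_k$. Let $f=\Pi f$ have norm $1$.

\pfstep{Estimate in the barrier.} Put $\rho=\frac12(0.4S-|d-S/2|)_+$ and $a=e^{k\rho}-1$. On $\supp a$, the function $w=W-\Omega^2$ has a lower bound $w_0>0$, and $|a'|^2\leq\frac12k^2w(a^2+1)$. We use the identity
\[
  \|A(af)\|^2=\Re\la aHf,af\ra+\|a'f\|^2.
\]
Since $Hf$ lies in the range of $\Pi$, we have $\|aHf\|\leq(\max\cJ)^2\|a\Pi\|$. Since $\slashed\Delta\geq k^2$ on $L^2_k$, we obtain
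\[
  \|\pa_r(af)\|^2+k^2(\Omega^2+w_0/2)\|af\|^2\leq(\Omega k+C)^2\|a\Pi\|^2+Ck^2.
\]
Taking the supremum over $f$ gives $\|a\Pi\|\lesssim 1$, and then $\|\pa_r(af)\|\lesssim k$. On $\supp\chi_1'$, we have $\rho\geq 0.195S$. Therefore $\|[H,\chi_1]\Pi\|\leq e^{-0.19Sk}$.

\pfstep{Comparison with the Dirichlet problem.} Let $H_I$ be the Dirichlet realization of $H$ on $I\times\Sph^2$, restricted to the same symmetry class. In case~\eqref{ItLoc1}, let $\Pi_I$ be the projection onto its ground state $R^{-1}\psi_kY_k$. In case~\eqref{ItLoc2}, let $\Pi_I=0$. Write $\{\tau^2\colon\tau\in\cJ\}=[E-b,E+b]$. By~\eqref{EqLevels} and the choice of $\delta_1$, we have $|H_I-E|\geq b+\delta_1^2$ on the range of $1-\Pi_I$. The operator $Z=(1-\Pi_I)\chi_1\Pi$ satisfies
\[
  (H_I-E)Z=Z(H-E)\Pi+(1-\Pi_I)[H,\chi_1]\Pi.
\]
Hence $(b+\delta_1^2)\|Z\|\leq b\|Z\|+e^{-0.19Sk}$. This proves~\eqref{ItLoc2}. It also proves~\eqref{ItLoc1}, since by~\eqref{EqAgmon} both $R^{-1}\psi_kY_k$ and its product with $\chi_1$ differ from $q_k$ by $\cO(e^{-0.4Sk})$.
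\end{proof}

\subsection{The modes of the cascade}
\label{SsPar}

The large parameter in the rest of the paper is $m\in\N$. With a small absolute constant $\gamma>0$, we define
\begin{equation}
\label{EqPar}
\begin{gathered}
  \eps=e^{-8Sm/15},\qquad \lambda=\eps^{1/2},\qquad \alpha=\tfrac1{64},\qquad J=\lceil\gamma\log_2(1/\eps)\rceil,\\
  m_j=2^jm,\qquad M=m_J,\qquad T=\eps^{-2}M^{10},\qquad T_*=(J+2)T.
\end{gathered}
\end{equation}
Thus $e^{-Sm}=\eps^{15/8}$ and $\eps^{-\gamma}\leq M\leq 2m\eps^{-\gamma}$.

We write $a\preceq b$, or $a=\cO_*(b)$, if $|a|\leq M^Cb$ for all sufficiently large $m$, where $C$ is an \emph{absolute constant which does not depend on $\gamma$}. For example, constants depending on $g$ are $\preceq 1$, as are $m$, $J$, and $\log T_*$; and $T_*\preceq\eps^{-2}$. Only finitely many exponents $C$ occur below. We fix $\gamma$ so small that $M^C\eps^\alpha\to 0$ for all of them. From now on, $m$ is always taken to be sufficiently large.

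For $0\leq j\leq J$, we put $\omega_j=\omega(m_j)$ and $e_j=q_{m_j}$. For $0\leq j<J$, the pump frequencies are
\[
  \sigma_j:=2\omega_j-\omega_{j+1}=\nu+\frac{3\fc}{2m_j}+\cO(m_j^{-2}).
\]
The error in~\eqref{EqQuasi} is too large for $e_0$ to be used over times of length $T$. We therefore set
\[
  \Pi_\sigma:=1_{[\sigma-\lambda,\sigma+\lambda]}(A),\qquad \tilde e_j:=\Pi_{\omega_j}e_j/\|\Pi_{\omega_j}e_j\|.
\]
The $\tilde e_j$ have distinct angular numbers, and are thus orthonormal.

\begin{lemma}[Improved quasimodes]
\label{LemmaImp}
We have
\[
  \|(A-\omega_j)\tilde e_j\|\preceq\eps^{2.1},\qquad \|\tilde e_j-e_j\|_{H^1}+\|B\tilde e_j-(2\omega_j)^{-1/2}e_j\|_{H^1}\preceq\eps^{1/2}.
\]
\end{lemma}
\begin{proof}
By~\eqref{EqQuasi} and the spectral theorem, $\|(1+A)(1-\Pi_{\omega_j})e_j\|\preceq\lambda^{-1}\eps^{1.8}$. This implies the second estimate. For $j\geq 1$, the first estimate follows directly from~\eqref{EqQuasi}. For $j=0$, it remains to bound $\Pi_{\omega_0}(R^{-1}f_m^+Y_m)$.

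Let $G$ solve $(H_m-\omega_0^2)G=f_m^+$ and vanish for $r\leq r_0$. On $\supp f_m^+$ we have $S-d\leq 0.002S$. Thus Lemma~\ref{LemmaGrowth} and Duhamel's formula give $|G|+|G'|\leq e^{-0.99Sm}$ on $(0,\infty)$. Let $\chi_2\in\CIc(\R)$ equal $1$ near $0$. Then
\[
  f_m^+=(H_m-\omega_0^2)\bigl(\chi_2(\lambda r)G\bigr)+[\pa_r^2,\chi_2(\lambda r)]G.
\]
We have $\|\Pi_{\omega_0}(H-\omega_0^2)\|\preceq\lambda$, and $\chi_2(\lambda r)$ is supported in an interval of length $\cO(\lambda^{-1})$. So both terms contribute $\preceq\lambda^{1/2}e^{-0.99Sm}\leq\eps^{2.1}$.
\end{proof}

\begin{lemma}[Waves which do not see the light ring]
\label{LemmaNeg}
Let $k\in m\Z$, and let $f=\Pi_\tau f\in L^2_k$. Then $\|\chi_1Bf\|\preceq\eps^{4\alpha}\|f\|$ in each of the following cases:
\begin{enumerate}
\item\label{ItN1} $\tau\leq 4\nu+2$;
\item\label{ItN2} $k\neq 0$, $\tau\leq\Omega|k|+\nu+\delta_1/2$, and $|\tau-\omega(|k|)|>M^{-4}$;
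\item\label{ItN3} $k\neq 0$ and $|\tau-\Omega|k|-3\nu|\leq\delta_1/2$.
\end{enumerate}
Moreover, if $k=m_j$ and $|\tau-\omega_j|\leq M^{-4}$, then
\begin{equation}
\label{EqN4}
  \|\chi_1Bf\|\preceq\eps^{4\alpha}\|f\|+|\la f,\tilde e_j\ra|.
\end{equation}
\end{lemma}
\begin{proof}
Case~\eqref{ItN1} follows from Lemma~\ref{LemmaLow}, since $\lambda^{1/8}=\eps^{4\alpha}$. Outside of this case we have $\|Bf\|\leq\|f\|$, and we apply Lemma~\ref{LemmaLoc} to $Bf$, noting that $e^{-Sm/6}\leq\eps^{1/4}$. This settles case~\eqref{ItN3}. In case~\eqref{ItN2}, we also use $|\la Bf,q_k\ra|\lesssim M^4\|(A-\omega(|k|))q_k\|\|f\|$ and~\eqref{EqQuasi}. For~\eqref{EqN4}, we use $\la Bf,e_j\ra=(2\omega_j)^{-1/2}\la f,\tilde e_j\ra+\cO_*(\eps^{1/2}\|f\|)$, which follows from Lemma~\ref{LemmaImp}.
\end{proof}

\begin{lemma}[Resonances]
\label{LemmaRes}
Let $k,k',k_1,\ldots,k_4$ be positive multiples of $m$.
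\begin{enumerate}
\item\label{ItR1} Suppose that $k_1+k_2=k_3+k_4\leq 2M$ and $|\omega(k_1)+\omega(k_2)-\omega(k_3)-\omega(k_4)|\leq 3M^{-4}$. Then $\{k_1,k_2\}=\{k_3,k_4\}$.
\item\label{ItR2} Suppose that $|\omega(k)+\omega(k')-\omega(k+k')-\sigma_j|\leq 3M^{-4}$. Assume that either {\rm(a)} $k=m_i$ for some $i$ and $k$ divides $k'$, or {\rm(b)} $k+k'=m_i$ for some $i\leq j+1$. Then $k=k'=m_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{EqExp}, $\omega(\ell+1)-2\omega(\ell)+\omega(\ell-1)=2\fc\ell^{-3}+\cO(\ell^{-4})$. If the two pairs in~\eqref{ItR1} differ, then the expression there is, up to sign, a nonempty sum of such second differences with $m\leq\ell\leq 2M$. Its absolute value is then at least $|\fc|(2M)^{-3}>3M^{-4}$.

In~\eqref{ItR2}, we divide $\omega(k)+\omega(k')-\omega(k+k')-\nu$ by $\sigma_j-\nu$. The hypothesis and~\eqref{EqExp} give
\[
  \frac{2m_j}{3}\Bigl(\frac1k+\frac1{k'}-\frac1{k+k'}\Bigr)=1+\cO(m^{-1}).
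\]
In case (a), write $k'=nk$. The left hand side is $2^{j-i}\cdot\frac23(1+\frac1{n(n+1)})$. The second factor equals $1$ for $n=1$, and lies in $(\frac23,\frac79]$ for $n\geq 2$. Thus $n=1$ and $i=j$. In case (b), the left hand side is at least $2m_j/m_i$, so $i=j+1$. Then part~\eqref{ItR1} applies to $k+k'=m_j+m_j$.
\end{proof}

\section{Construction of the incoming waves}
\label{SIn}

We construct waves $\beta_j$ for $-1\leq j<J$. The wave $\beta_{-1}$ fills the mode $e_0$ by tunneling. For $j\geq 0$, the wave $\beta_j$ is the pump for the transfer from $e_j$ to $e_{j+1}$.

\subsection{Profiles}

Fix an even $\ell_*$ with $\ell_*(\ell_*+1)W>4\nu^2$ on $(0,r_0]$. For $j\geq 0$, let $p_j$ be a smooth axisymmetric solution of $(H-\sigma_j^2)p_j=0$ on $\R^3$ of degree $\ell_*$. By the choice of $\ell_*$, its radial part does not vanish on $(0,r_0]$. Its angular part does not vanish at the equator since $\ell_*$ is even. We may thus normalize $p_j$ to equal $1$ on the light ring. The $p_j$ are real, and they are bounded in $\mathcal C^1$ uniformly in $j$ and $m$.

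The function $e_j^2\bar e_{j+1}$ is nonnegative. It is exponentially small in $m_j$ outside any fixed neighborhood of the ring, and its integral is $\gtrsim m_j^{1/2}$ by the Gaussian asymptotics of $\psi_\ell$ and $Y_\ell$. Therefore, the coupling constants
\begin{equation}
\label{EqK}
  K_j:=3(2\omega_j)^{-1}(2\omega_{j+1})^{-1/2}\int N^2p_je_j^2\bar e_{j+1}\,\dd\mu\quad\text{are real and satisfy}\quad K_j\geq M^{-2}.
\end{equation}

For $j=-1$, put $\sigma_{-1}=\omega_0$. Let $G_{-1}$ solve $(H_m-\omega_0^2)G_{-1}=\chi\psi_m$ and vanish for $r\leq r_-$. Then $p_{-1}:=R^{-1}G_{-1}Y_m$ satisfies
\[
  (H-\omega_0^2)p_{-1}=e_0.
\]

For all $j\geq -1$ we thus have $p_j=R^{-1}G_jY^{(j)}$, where $Y^{(j)}$ is a normalized spherical harmonic. Let $\mathsf b_j=\sup(|G_j|+|G_j'|)$. For $j\geq 0$, the degree is fixed and $\sigma_j=\nu+o(1)$, so $\mathsf b_j\lesssim 1$. By~\eqref{EqAgmon}, Lemma~\ref{LemmaGrowth}, and Duhamel's formula,
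\[
  \mathsf b_{-1}\leq e^{1.01Sm}\leq\eps^{-1.9}.
\]

For $r\geq m^3$, we have $G_j''+\sigma_j^2G_j=V_jG_j$ with $|\pa_r^nV_j|\leq C_nm^2r^{-2-n}$. There we write $G_j=G_j^++G_j^-$, where $G_j^\pm$ is a multiple of the Jost solution $e^{\pm i\sigma_jr}a_\pm(r)$, $a_\pm(\infty)=1$. The Jost solutions are obtained by iteration from $a_\pm'(r)=-\int_r^\infty e^{\pm2i\sigma_j(s-r)}V_ja_\pm\,\dd s$. One integration by parts in this formula, and the ODE, give
\begin{equation}
\label{EqJost}
  |(\pa_r\mp i\sigma_j)G_j^\pm|\preceq\mathsf b_jr^{-2},\qquad |\pa_r^nG_j^\pm|\leq C_nm^n\mathsf b_j.
\end{equation}

\subsection{The model system}

Fix $0\leq b\in\CIc((0,1))$ with integral $1$, and define $s_*\in(0,1)$ by $\tanh s_*=2^{-1/2}$. Put $c_{-1}=1$ and $c_j=2^{j-1/2}s_*$ for $j\geq 0$. We define the pulses
\[
  b_j(t)=\frac{c_j}{T}\,b\Bigl(\frac{t-T_*}{T}-j-1\Bigr),\qquad -1\leq j<J.
\]
They have consecutive disjoint supports in $(T_*,2T_*-T)$. With the conventions $y_{-1}=1$ and $b_J=0$, the model system is
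\begin{equation}
\label{EqModel}
  \dot y_j=b_{j-1}y_{j-1}^2-2b_j\bar y_jy_{j+1},\qquad 0\leq j\leq J.
\end{equation}
Let $y^0$ be its solution with $y^0(0)=0$. The first pulse raises $y_0^0$ to $1$. During the pulse $b_j$, $j\geq 0$, only $y_j^0$ and $y_{j+1}^0$ change, and they are given by
\[
  y_j^0=\frac{2^{-j}}{\cosh s},\qquad y_{j+1}^0=2^{-j-1/2}\tanh s,\qquad s(t)=2^{1/2-j}\int_0^tb_j\in[0,s_*].
\]
Therefore $|y_i^0|\leq 1$ for all $i$, and
\begin{equation}
\label{EqModelProp}
  y_J^0(2T_*)=2^{-J};\qquad |y_j^0|,\,|y_{j+1}^0|\leq 2^{-j}\ \text{and}\ y_i^0=0\ (i\geq j+2)\quad\text{on}\ \supp b_j.
\end{equation}

\subsection{Modulation}

Let $\cK$ be the set of all $\Theta=(\Theta_0,\ldots,\Theta_J)\colon[0,2T_*]\to\R^{J+1}$ with $\Theta(0)=0$ whose components have Lipschitz constant at most $M\eps^2$. This set is convex, and compact in the supremum norm. Let $\Theta^\sharp$ be the mollification of $\Theta$ at the scale $\eps^{-1}$. On the supports of the pulses, we have $|\Theta^\sharp_j-\Theta_j|\preceq\eps$ and $|\pa_t^n\Theta_j^\sharp|\leq C_nM\eps^{n+1}$ for $n\geq 1$. Define
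\begin{equation}
\label{Eqh}
  h_{-1}=i\eps(2\omega_0)^{1/2}b_{-1}e^{-i\Theta_0^\sharp},\qquad h_j=-\frac{ib_j}{\eps K_j}e^{-i(2\Theta_j^\sharp-\Theta_{j+1}^\sharp)}\quad(j\geq 0).
\end{equation}
The functions $|h_j|$ do not depend on $\Theta$. For $j\geq 0$, we have
\begin{equation}
\label{EqhBd}
  |h_j|\lesssim\eps M^{-7},\quad |h_j'|\preceq\eps^3,\quad |h_j''|+|h_j'''|\preceq\eps^4;\qquad |h_{-1}|\preceq\eps^3,\quad |h_{-1}'|+|h_{-1}''|\preceq\eps^5.
\end{equation}
Let $\rho(r)=r\chi_3(r/m^3)$, where $\chi_3\in[0,1]$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. We set
\[
  \beta_j=e^{-i\sigma_jt}R^{-1}Y^{(j)}\sum_\pm h_j(t\mp\rho(r))G_j^\pm,\qquad \beta=\beta_\Theta=\sum_{j=-1}^{J-1}(\beta_j+\bar\beta_j).
\]
For $r\leq m^3$, this is to be read as $\beta_j=e^{-i\sigma_jt}h_j(t)p_j$.

\begin{lemma}[Properties of the incoming waves]
\label{LemmaIn}
The following hold uniformly in $\Theta\in\cK$.
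\begin{enumerate}
\item\label{ItIn1} For $j\geq 0$, we have $|\beta_j|\preceq\eps\la r\ra^{-1}$ and $|\pa_t(e^{i\sigma_jt}\beta_j)|\preceq\eps^3\la r\ra^{-1}$. Moreover, $P\beta_j=e^{-i\sigma_jt}F$ with
\begin{equation}
\label{EqF}
  |F|\preceq\eps^3\la r\ra^{-3},\qquad |\pa_tF|\preceq\eps^4\la r\ra^{-3}.
\end{equation}
\item\label{ItIn2} We have $|\beta_{-1}|\preceq\eps^{1.1}\la r\ra^{-1}$ and $|P\beta_{-1}-e^{-i\omega_0t}h_{-1}e_0|\preceq\eps^{3.1}\la r\ra^{-3}$.
\item\label{ItIn3} For $t\leq 0$, the function $\beta$ is supported in $T_*\leq t+r\leq 2T_*$. For each $n$, we have $\sup_{t\leq 0}\|\beta[t]\|_n\leq M^{-1}$ once $m$ is large enough.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference $P\beta_j-e^{-i\sigma_jt}h_j(t)(H-\sigma_j^2)p_j$ equals $e^{-i\sigma_jt}(h_j''-2i\sigma_jh_j')p_j$ for $r\leq m^3$. For $r\geq m^3$ it equals
\[
  e^{-i\sigma_jt}R^{-1}Y^{(j)}\sum_\pm\Bigl((1-\rho'^2)h_j''(t\mp\rho)\pm h_j'(t\mp\rho)\bigl(2\rho'\pa_r\mp2i\sigma_j+\rho''\bigr)\Bigr)G_j^\pm.
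\]
For $r\geq 2m^3$, only the terms $\pm2h_j'(t\mp r)(\pa_r\mp i\sigma_j)G_j^\pm$ remain. Parts~\eqref{ItIn1} and \eqref{ItIn2} now follow from~\eqref{EqJost} and \eqref{EqhBd}.

For $t\leq 0$, only the terms with $h_j(t+r)$ are present in $\beta$, which gives the support property. Every derivative of $h_j$ is bounded by a constant times $\sup|h_j|$. Hence the $H^{n+1}\times H^n$ norm of $\beta[t]$ is at most
\[
  C_nm^{n+1}T_*^{1/2}\bigl(\eps M^{-7}+M^C\eps^{1.1}\bigr)=o(M^{-1}),
\]
since $M$ is exponentially large in $m$. Finally, \eqref{EqJost} gives $\pa_t\beta=R^{-1}\pa_r(R\beta)+\cO_*(\eps r^{-3})$. After an integration by parts, Hardy's inequality yields $\|\pa_t\beta\|_{\dot H^{-1}}\lesssim\|\beta\|+\cO_*(\eps)$.
\end{proof}

\section{Analysis of the nonlinear equation}
\label{SNl}

From now on, the regions $\cS[t_0,t_1]$ are defined with $L=T_*$.

\begin{prop}[The cascade]
\label{PropCascade}
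Let $m$ be sufficiently large. Then for every $t_0\leq 0$, there exists $\Theta\in\cK$ so that the solution $u$ of~\eqref{EqNLW} with $u[t_0]=\beta_\Theta[t_0]$ satisfies
\begin{equation}
\label{EqCascade}
  |\la u(2T_*),e_J\ra|\geq\eps M^{-2}.
\end{equation}
Moreover, with a constant $C_m$ which does not depend on $t_0$,
\begin{equation}
\label{EqEarly}
  \|u\|_{L^3L^6(\cS[t_0,t_1])}\leq C_m(1+|t_1|)^{-1/3},\qquad t_0\leq t_1\leq 0.
\end{equation}
\end{prop}

The proof occupies this section. The function $\beta$ is invariant under $\theta\mapsto\pi-\theta$ and under $\varphi\mapsto\varphi+2\pi/m$, and so is $u$. We thus work in $\bigoplus_{k\in m\Z}L^2_k$.

\subsection{Early times; choice of the phases}
\label{SsPhase}

Let $\Theta\in\cK$ be arbitrary. The function $u':=u-\beta$ has vanishing data at $t_0$, it vanishes for $t+r\leq T_*$, and
\begin{equation}
\label{Equ'}
  Pu'=-N^2u^3-P\beta.
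\end{equation}
By Lemma~\ref{LemmaIn}, the norms over $\cS[t_0,t_1]$ satisfy
\[
  \mathsf f(t_1):=\|P\beta\|_{L^1L^2}+\|\beta\|_{L^3L^6}^3\preceq\frac{\eps^3T_*^{1/2}}{T_*+|t_1|}.
\]
Let $\cE(t_1)$ be the left hand side in Lemma~\ref{LemmaStrip}\eqref{ItStripLin} for $v=u'$. Then $\cE\lesssim\mathsf f+T_*\cE^3$. Since $T_*\mathsf f^2\preceq\eps^6$, continuity in $t_1$ gives $\cE\lesssim\mathsf f$. This proves~\eqref{EqEarly}. It also shows that at $t=0$, the $L^2$-norms of $\pa u'$ and $u'$ over $r\leq 5T_*$ are $\preceq\eps^3T_*^{-1/2}$ and $\preceq\eps^3T_*^{1/2}$, respectively.

We multiply $u'[0]$ by a cutoff function of $r/T_*$ which is $1$ for $r\leq 4T_*$ and $0$ for $r\geq 5T_*$. For $t\geq 0$, we now let $u=\beta+u'$ denote the solution with these modified data. By finite speed of propagation, this does not change the left hand side of~\eqref{EqCascade}. We pass to
\[
  \zeta=2^{-1/2}\bigl(A^{1/2}u'+iA^{-1/2}\pa_tu'\bigr),\qquad u'=B(\zeta+\bar\zeta).
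\]
Then~\eqref{Equ'} becomes
\begin{equation}
\label{EqZeta}
  i\pa_t\zeta=A\zeta+B(N^2u^3+P\beta),\qquad \|\zeta(0)\|_X\preceq\eps^3.
\end{equation}
For the bound on $\zeta(0)$, we used $\|A^{1/2}u'\|^2\leq\|u'\|\|Au'\|$, the bound $\|\pa_tu'\|_{L^{3/2}}\lesssim T_*^{1/2}\|\pa_tu'\|$, and~\eqref{EqSob}. Let $\Pi^\perp$ be the orthogonal projection off $\tilde e_0,\ldots,\tilde e_J$, and write
\[
  \zeta=\sum_{j=0}^Jz_j\tilde e_j+w,\qquad z_j=\la\zeta,\tilde e_j\ra,\qquad w=\Pi^\perp\zeta.
\]

We define the nonlinear frequency shifts by
\[
  \Lambda_j(t)=\frac1{2\omega_j}\int N^2|e_j|^2\Bigl(\sum_{i=0}^J\frac{6-3\delta_{ij}}{2\omega_i}\min(|z_i|,2\eps)^2|e_i|^2+6\sum_{i=0}^{J-1}|h_i|^2p_i^2\Bigr)\dd\mu.
\]
Since $|e_i|^2\lesssim m_i^{3/2}$, we have $0\leq\Lambda_j\leq M\eps^2$. Thus $\Theta\mapsto(\int_0^t\Lambda_j)_j$ maps $\cK$ to itself. This map is continuous, since $\beta_\Theta$ depends continuously on $\Theta$ in the smooth topology, and $u$ depends continuously on its data. By Schauder's theorem, it has a fixed point. \emph{We fix such a $\Theta$ from now on}, so that
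\begin{equation}
\label{EqLock}
  \dot\Theta_j=\Lambda_j\quad\text{on}\ [0,2T_*].
\end{equation}

Put $y_j=\eps^{-1}e^{i\omega_jt+i\Theta_j}z_j$. We claim that on $[0,2T_*]$,
\begin{equation}
\label{EqBoot}
  \|w\|_X\leq\eps^{1+2\alpha},\qquad \max_j|y_j-y_j^0|\leq\eps^{2\alpha}.
\end{equation}
These bounds hold strictly at $t=0$. In \S\S\ref{SsInter}--\ref{SsAmp}, we assume them on an interval $[0,t']\subset[0,2T_*]$, and we prove that on this interval the left hand sides are $\preceq\eps^{1+3\alpha}$ and $\preceq\eps^{3\alpha}$, respectively. By the choice of $\gamma$ and continuity, this proves the claim. Note that~\eqref{EqBoot} implies $|z_j|\leq 2\eps$, so the truncation in $\Lambda_j$ is inactive.

\subsection{Resonant interactions}
\label{SsInter}

We call $(2\omega_j)^{-1/2}z_je_j$, $0\leq j\leq J$, the \emph{ring waves}, and $\beta_j$, $0\leq j<J$, the \emph{pump waves}. We give them the sign $+$, and we give their complex conjugates the sign $-$. Let $\Phi$ be the sum of all of these waves of both signs, and let $v=B(w+\bar w)$.

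For $0\leq t\leq 2T_*$, the function $\beta$ is supported in $r\leq 2T_*$, where $\la r\ra^{-1}$ has $L^3\cap L^6$ norm $\preceq 1$. Thus Lemmas~\ref{LemmaImp} and \ref{LemmaIn} give
\begin{equation}
\label{EqSizes}
  \|\Phi\|_{L^3\cap L^6}\preceq\eps,\qquad \|v\|_{L^3\cap L^6}\preceq\eps^{1+2\alpha},\qquad \|u-\Phi-v\|_{L^3\cap L^6}\preceq\eps^{1.1}.
\end{equation}
Pairing~\eqref{EqZeta} with $\tilde e_j$ now shows that $|\pa_t(e^{i\omega_jt}z_j)|\preceq\eps^3$. Each summand of $\Phi$ therefore has the form $e^{-i\sigma t}\Psi$, with
\[
  |\Psi|\preceq\eps\la r\ra^{-1},\qquad |\pa_t\Psi|\preceq\eps^3\la r\ra^{-1}.
\]
Its frequency and angular number are $(\sigma,k)=\pm(\omega_j,m_j)$ or $\pm(\sigma_j,0)$. A product of two or three such waves has
\begin{equation}
\label{EqFreq}
  \sigma=\Omega k+\mathsf n\nu+\cO(m^{-1}),\qquad \mathsf n=\text{the sum of the signs of the factors}.
\end{equation}
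If one factor is a ring wave, then the product is supported in $r\in I$. In this case, by~\eqref{EqAgmon}, its pointwise bound improves by a factor of $\eps^{1/2}$ where $\chi_1\neq 1$.

Put $V=3N^2\Phi^2$. By~\eqref{EqSob} and \eqref{EqSizes}, equation~\eqref{EqZeta} takes the form
\begin{equation}
\label{EqZeta2}
  i\pa_t\zeta=A\zeta+B\Bigl(\sum e^{-i\sigma t}F+Vv\Bigr)+\cO_*(\eps^{3+4\alpha})\quad\text{in}\ X.
\end{equation}
The sum runs over $\cO(J^3)$ \emph{forcing terms}. These are the products in $N^2\Phi^3$, the terms $P\beta_j$ for $j\geq 0$ and $e^{-i\omega_0t}h_{-1}e_0$, and the conjugates of the latter two kinds. Each $F$ has a definite angular number $k$ and satisfies~\eqref{EqF}. We discard the terms which vanish identically. We call a forcing term \emph{resonant} if $k>0$ and $|\sigma-\omega(k)|\leq M^{-4}$.

\begin{lemma}[Forcing terms]
\label{LemmaForce}
Every resonant term has $(\sigma,k)=(\omega_j,m_j)$ for some $j$. For fixed $j$, the sum of $(2\omega_j)^{-1/2}e^{-i\sigma t}\la F,e_j\ra$ over the resonant terms is
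\begin{equation}
\label{EqResSum}
  \Lambda_jz_j+K_{j-1}e^{i\sigma_{j-1}t}\bar h_{j-1}z_{j-1}^2+2K_je^{-i\sigma_jt}h_j\bar z_jz_{j+1}.
\end{equation}
Here the last term is absent for $j=J$, and for $j=0$ the middle term is to be replaced by $(2\omega_0)^{-1/2}\|e_0\|^2e^{-i\omega_0t}h_{-1}$. Moreover, every forcing term satisfies
\begin{equation}
\label{EqForceSmall}
  \|\Pi_\sigma\Pi^\perp BF\|_X\preceq\eps^{3+4\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
\pfstep{The resonant terms.} By~\eqref{EqFreq}, a resonant product in $N^2\Phi^3$ has the signs $+,+,-$. Since $k>0$, there are four possibilities.
\begin{itemize}
\item There are three ring waves. By Lemma~\ref{LemmaRes}\eqref{ItR1}, the product is a multiple of $|z_i|^2z_j$.
\item There are one ring wave of sign $+$ and two pump waves of opposite signs. On $r\in I$, different pumps have disjoint supports in time. Thus the product is a multiple of $|h_i|^2z_j$.
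\item There are two ring waves of sign $+$ and a pump $\bar\beta_i$. By case (a) of Lemma~\ref{LemmaRes}\eqref{ItR2}, the product is a multiple of $\bar h_iz_i^2$.
\item There are ring waves with angular numbers $m_a$ and $-m_b$, where $a>b$, and a pump $\beta_i$. Apply case (a) to the pair $m_b$, $m_a-m_b$. The product is a multiple of $h_i\bar z_iz_{i+1}$.
\end{itemize}
In each case, $\sigma=\omega(k)$ exactly. Counting multiplicities, the first two kinds sum to $\Lambda_jz_j$. By~\eqref{EqK}, the last two kinds give the other terms of~\eqref{EqResSum}. The only remaining resonant term is $e^{-i\omega_0t}h_{-1}e_0$.

\pfstep{Proof of~\eqref{EqForceSmall}.} Since $|\sigma|\preceq 1$, it suffices to bound the $L^2$-norm. If $k<0$, then $\sigma<-1$, and so $\Pi_\sigma=0$. If $k=0$, then $|\sigma|\leq 4\nu$, and we use Lemma~\ref{LemmaLow} and $\|\la r\ra F\|\preceq\eps^3$.

If $k>0$, we must bound $\la F,Bf'\ra$, where $f'=\Pi^\perp f$ and $f=\Pi_\sigma f\in L^2_k$ has norm $1$. If the term is not resonant, then $f'=f$. If it is resonant, then $f'=f-\la f,\tilde e_j\ra\tilde e_j$ and $\sigma=\omega_j$. In both cases, $f'=\Pi_\sigma f'$ is orthogonal to all $\tilde e_j$. By~\eqref{EqFreq}, one of the cases of Lemma~\ref{LemmaNeg} or~\eqref{EqN4} applies, and gives $\|\chi_1Bf'\|\preceq\eps^{4\alpha}$. Since $\|(1-\chi_1)F\|\preceq\eps^{3.5}$, we are done.
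\end{proof}

Next, we expand $V=\sum e^{-i\sigma t}V_\sigma$ into $\cO(J^2)$ products of two waves. These satisfy $|V_\sigma|\preceq\eps^2\la r\ra^{-2}$ and $|\pa_tV_\sigma|\preceq\eps^4\la r\ra^{-2}$. To each product we associate the form
\[
  Q_t(f,f')=\int V_\sigma(t)\,\ol{Bf}\;\ol{Bf'}\,\dd\mu.
\]
By~\eqref{EqSob}, the forms $Q_t$ and $\pa_tQ_t$ have norms $\preceq\eps^2$ and $\preceq\eps^4$ on $L^2\times L^2$.

\begin{lemma}[Pair creation]
\label{LemmaPair}
If $f=\Pi_\tau f$, $f'=\Pi_{\tau'}f'$, and $|\tau+\tau'-\sigma|\leq 3\lambda$, then
\[
  |Q_t(f,f')|\preceq\eps^2\Bigl(\eps^{2\alpha}\|f\|+\sum_j|\la f,\tilde e_j\ra|\Bigr)\|f'\|.
\]
\end{lemma}
\begin{proof}
If both factors of $V_\sigma$ are pump waves, then $\tau$ and $\tau'$ are bounded, and Lemma~\ref{LemmaLow} applies. Otherwise, we may replace $V_\sigma$ by $\chi_1^2V_\sigma$. Let $k_0$ be the angular number of $V_\sigma$. We decompose $f$ and $f'$ into components $f_k$ and $f'_{k'}$ with angular numbers $k,k'\in m\Z$. Only the pairs with $k+k'=k_0$ contribute. By Cauchy--Schwarz, the pairs for which one of the cases \eqref{ItN1}--\eqref{ItN3} of Lemma~\ref{LemmaNeg} applies to $f_k$ or to $f'_{k'}$ contribute $\preceq\eps^{2+4\alpha}\|f\|\|f'\|$ in total.

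For any other pair, we have $\tau\geq\Omega|k|+\nu-\delta_1/4$ and $\tau>4\nu$, and likewise for $\tau'$. By~\eqref{EqFreq},
\[
  \Omega(k+k')+\mathsf n\nu+o(1)=\tau+\tau'\geq\Omega(|k|+|k'|)+2\nu-\delta_1/2,\qquad \mathsf n\in\{-2,0,2\}.
\]
This forces $\mathsf n=2$ and $k,k'\geq 0$. It also gives $\tau\leq\Omega k+\nu+\delta_1/2$, and likewise for $\tau'$. In particular, $k,k'>0$. Since case~\eqref{ItN2} does not apply, $\tau$ and $\tau'$ lie within $M^{-4}$ of $\omega(k)$ and $\omega(k')$, respectively. Thus
\[
  |\omega(k)+\omega(k')-\sigma|\leq 3M^{-4}.
\]

If $V_\sigma$ comes from two ring waves, then $k$ is one of the $m_j$ by Lemma~\ref{LemmaRes}\eqref{ItR1}. The same holds, by case (b) of Lemma~\ref{LemmaRes}\eqref{ItR2}, if $V_\sigma$ comes from $z_ie_i$ and $\beta_j$ with $i\leq j+1$. In both situations, \eqref{EqN4} gives the claim. Finally, if $V_\sigma$ comes from $z_ie_i$ and $\beta_j$ with $i\geq j+2$, then $|z_i|\leq\eps^{1+2\alpha}$ on $\supp h_j$ by~\eqref{EqModelProp} and \eqref{EqBoot}. Hence $|V_\sigma|\preceq\eps^{2+2\alpha}$, and the claim is immediate.
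\end{proof}

\subsection{Estimate for the remainder}

By Lemma~\ref{LemmaImp}, $\|[\Pi^\perp,A]\zeta\|_X\preceq\eps^{3.1}$. We apply $\Pi^\perp$ to~\eqref{EqZeta2}, and we remove the forcing terms by setting
\[
  \tilde w=w+\sum e^{-i\sigma t}(A-\sigma)^{-1}(1-\Pi_\sigma)\Pi^\perp BF.
\]
By~\eqref{EqF}, we have $\|\tilde w-w\|_X\preceq\lambda^{-1}\eps^3=\eps^{2.5}$. In particular,
\begin{equation}
\label{EqOrth}
  \|\tilde w\|_X\leq 2\eps^{1+2\alpha},\qquad \|\tilde w(0)\|_X\preceq\eps^{2.5},\qquad |\la\tilde w,\tilde e_j\ra|\preceq\eps^{2.5}.
\end{equation}
In the equation for $\tilde w$, the terms in which $\pa_t$ falls on $F$ are $\cO_*(\eps^{3.5})$. Using~\eqref{EqForceSmall}, we obtain
\begin{equation}
\label{Eqw}
  i\pa_t\tilde w=A\tilde w+\Pi^\perp BVB(\tilde w+\ol{\tilde w})+\cO_*(\eps^{3+4\alpha})\quad\text{in}\ X.
\end{equation}
The operators $A$ and $BVB$ are symmetric. Therefore, \eqref{EqOrth} and \eqref{Eqw} give
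\begin{equation}
\label{EqNumber}
  \frac{\dd}{\dd t}\|\tilde w\|^2=2\Im\sum e^{-i\sigma t}Q_t(\tilde w,\tilde w)+\cO_*(\eps^{4+6\alpha}).
\end{equation}

We show that each summand is a time derivative up to an acceptable error. Set
\[
  \mathcal G(t,s)=e^{-i\sigma(t+s)}Q_t\bigl(e^{-isA}\tilde w(t),e^{-isA}\tilde w(t)\bigr).
\]
Then $|\mathcal G|\preceq\eps^4$, and $|(\pa_t-\pa_s)\mathcal G|\preceq\eps^6$ by~\eqref{Eqw}. Fix a Schwartz function $\phi$ with integral $1$ whose Fourier transform is supported in $[-1,1]$. Let $\vartheta(s)=1_{s>0}-\int_{-\infty}^s\phi$, which is rapidly decaying. The function $\mathcal C(t)=\int\vartheta(\lambda s)\mathcal G(t,s)\,\dd s$ satisfies $|\mathcal C|\preceq\eps^{3.5}$, and an integration by parts gives
\begin{equation}
\label{EqNF}
  \mathcal G(t,0)=-\dot{\mathcal C}(t)+\int\lambda\phi(\lambda s)\mathcal G(t,s)\,\dd s+\cO_*(\eps^{5.5}).
\end{equation}

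To estimate the integral, fix $\chi_4\in\CIc((-1,1))$ whose integer translates sum to $1$. Write $\tilde w=\sum_{n\geq 0}w_n$ with $w_n=\chi_4(A/\lambda-n)\tilde w$. By the Fourier support property of $\phi$, only the pairs $(w_n,w_{n'})$ with $|(n+n')\lambda-\sigma|\leq 3\lambda$ contribute. There are at most seven $n'$ for each $n$, and Lemma~\ref{LemmaPair} applies to these pairs.

For each $j$, the pairing $\la e^{-isA}w_n,\tilde e_j\ra$ vanishes for all but $\cO(1)$ values of $n$. The function $a\mapsto e^{isa}\chi_4(a/\lambda-n)$ has Lipschitz constant $\lesssim\lambda^{-1}+|s|$. Hence Lemma~\ref{LemmaImp} and~\eqref{EqOrth} give
\[
  |\la e^{-isA}w_n,\tilde e_j\ra|\preceq|\la\tilde w,\tilde e_j\ra|+(\lambda^{-1}+|s|)\eps^{2.1}\|\tilde w\|\preceq(1+\lambda|s|)\eps^{2.5}.
\]
Summing over the pairs by Cauchy--Schwarz, we find that the integral in~\eqref{EqNF} is
\[
  \preceq\eps^{2+2\alpha}\|\tilde w\|^2+\eps^{4.5}\|\tilde w\|\preceq\eps^{4+6\alpha}.
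\]

We now integrate~\eqref{EqNumber} over a time interval of length at most $2T_*\preceq\eps^{-2}$, and obtain $\|\tilde w\|\preceq\eps^{1+3\alpha}$. Next, $\|V\|_{L^3\cap L^6}\preceq\eps^2$. By~\eqref{EqSob}, the second term on the right in~\eqref{Eqw} therefore has $X$-norm $\preceq\eps^2\|\tilde w\|\preceq\eps^{3+3\alpha}$. Duhamel's formula in $X$ gives
\begin{equation}
\label{EqwImp}
  \|w\|_X\preceq\eps^{1+3\alpha}.
\end{equation}

\subsection{Estimate for the amplitudes}
\label{SsAmp}

We pair~\eqref{EqZeta2} with $\tilde e_j$. By Lemma~\ref{LemmaImp} and~\eqref{EqwImp},
\[
  i\dot z_j=\omega_jz_j+(2\omega_j)^{-1/2}\sum e^{-i\sigma t}\la F,e_j\ra+\cO_*(\eps^{3+3\alpha}).
\]
We rewrite this as an integral equation for $y_j$. The last term contributes $\cO_*(\eps^{3\alpha})$.

Only forcing terms with $k=m_j$ appear. If such a term is not resonant, then $|\sigma-\omega_j|>M^{-4}$. An integration by parts, using~\eqref{EqF} and $|\dot\Theta_j|\preceq\eps^2$, shows that it contributes $\cO_*(\eps)$ to $y_j$.

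The resonant terms are given by~\eqref{EqResSum}. The term $\Lambda_jz_j$ is cancelled exactly, by~\eqref{EqLock}. By the choice~\eqref{Eqh} of the $h_j$, the other two terms give the right hand side of~\eqref{EqModel}, up to factors $1+\cO_*(\eps)$ which come from $\Theta^\sharp-\Theta$ and $\|e_0\|^2$. Thus
\[
  y_j(t)=\int_0^t\bigl(b_{j-1}y_{j-1}^2-2b_j\bar y_jy_{j+1}\bigr)\,\dd t''+\cO_*(\eps^{3\alpha}).
\]
Let $\Delta=\max_j|y_j-y_j^0|$. Since $\Delta\leq\eps^{2\alpha}\leq 2^{-J}$, the bounds~\eqref{EqModelProp} give
\[
  \Delta(t)\leq\cO_*(\eps^{3\alpha})+6\int_0^t\sum_{j=0}^{J-1}2^{-j}b_j\Delta\,\dd t''.
\]
Each $2^{-j}b_j$ has integral less than $1$, and $e^{6J}\leq M^9$. Gr\"onwall's inequality thus yields $\Delta\preceq\eps^{3\alpha}$. Together with~\eqref{EqwImp}, this proves~\eqref{EqBoot} on $[0,2T_*]$.

Finally, the only summand of $\Phi$ with angular number $M$ is $(2\omega_J)^{-1/2}z_Je_J$. By~\eqref{EqSizes}, \eqref{EqBoot}, and \eqref{EqModelProp},
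\[
  |\la u(2T_*),e_J\ra|=(2\omega_J)^{-1/2}2^{-J}\eps+\cO_*(\eps^{1+2\alpha})\geq\eps M^{-2}.
\]
No estimate in this section depended on $t_0$. The proof of Proposition~\ref{PropCascade} is complete.\qed

\section{Proof of the main theorem}
\label{SPf}

We set $s_0=\lceil 2/\gamma\rceil+11$. Since $\eps\geq M^{-1/\gamma}$, we have $2T_*\leq M^{s_0}$.

\subsection{Norm explosion}

Let $\chi_\cU\in\CIc(\cU)$ be axisymmetric and equal to $1$ near the light ring. Then $\|(1-\chi_\cU)e_J\|\leq e^{-cM}$ for some $c>0$. Integrating by parts $s_0$ times in $\varphi$, we obtain, for every smooth $f\in L^6$,
\[
  |\la f,e_J\ra|\lesssim M^{-s_0}\|f\|_{H^{s_0}(\cU)}+e^{-cM}\|f\|_{L^6}.
\]
Hence, given $C_0$, the following holds for all large $m$:
\begin{equation}
\label{EqDetect}
  \|f\|_{L^6}\leq C_0\quad\text{and}\quad|\la f,e_J\ra|\geq\tfrac12\eps M^{-2}\quad\Longrightarrow\quad\|f\|_{H^{s_0}(\cU)}\geq M.
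\end{equation}
The $L^6$-norm of a solution is controlled by its conserved energy. Thus Theorem~\ref{ThmMain}\eqref{ItExplosion}, with $\delta=M^{-1}$, follows from Proposition~\ref{PropCascade} for $t_0=0$ and Lemma~\ref{LemmaIn}\eqref{ItIn3}.

\subsection{Generic solutions}

Let $\mathcal Z\subset\cD$ be the set of data for which $\liminf_{t\to\infty}E_\varrho(t)=0$ for every $\varrho<\infty$. For $l\in\N$, let
\[
  \mathcal V_l=\Bigl\{\bu\in\cD\colon\sup_{t\geq 0}\|u(t)\|_{H^{s_0}(\cU)}>l\Bigr\}.
\]
By continuous dependence on the data, $\mathcal V_l$ is open.

\begin{prop}[Adding the cascade to a dispersing solution]
\label{PropGlue}
For all $l$, we have $\mathcal Z\subset\ol{\mathcal V_l}$.
\end{prop}
\begin{proof}
Let $\bu\in\mathcal Z$, with solution $u$. By a diagonal argument, there are times $t_i\to\infty$ with $E_\varrho(t_i)\to 0$ for every $\varrho$. Put $u_i^\flat(t)=u(t+t_i)$. The local energy inequality $E_\varrho(t_i+t)\leq E_{\varrho+|t|}(t_i)$ shows that $u_i^\flat[t]\to 0$ in $H^1_{\rm loc}\times L^2_{\rm loc}$, locally uniformly in $t$.

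Fix $n$, and then a large $m$. Let $u_i^\sharp$ be the solution given by Proposition~\ref{PropCascade} for $t_0=-t_i$. Let $u_i$ be the solution of~\eqref{EqNLW} with
\[
  u_i[-t_i]=\bu_i:=\bu+u_i^\sharp[-t_i].
\]
By Lemma~\ref{LemmaIn}\eqref{ItIn3}, we have $\|\bu_i-\bu\|_n\leq M^{-1}$. In particular, the energies of $u_i$, $u_i^\flat$, and $u_i^\sharp$ are bounded uniformly in $i$ and $m$.

\pfstep{The two waves cross.} The function $v_i=u_i-u_i^\flat-u_i^\sharp$ has vanishing data at $t=-t_i$. It vanishes for $t+r\leq T_*$ by finite speed of propagation, and
\begin{equation}
\label{EqGlue}
  |Pv_i|\lesssim|u_i^\flat||u_i^\sharp|\bigl(|u_i^\flat|+|u_i^\sharp|\bigr)+\bigl(|u_i^\flat|^2+|u_i^\sharp|^2\bigr)|v_i|+|v_i|^3.
\end{equation}
By Lemma~\ref{LemmaStrip}\eqref{ItStripNl} and~\eqref{EqEarly}, the norms of $u_i^\flat$ and $u_i^\sharp$ in $L^3L^6(\cS[-t_i,0])$ are bounded uniformly in $i$.

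The first term on the right in~\eqref{EqGlue} tends to $0$ in $L^1L^2(\cS[-t_i,0])$. Indeed, by~\eqref{EqEarly}, the part $t\leq t_1$ is small uniformly in $i$ when $|t_1|$ is large. On the remaining bounded region $\cS[t_1,0]$, we have $u_i^\flat\to 0$ in $L^3L^6$.

Split $[-t_i,0]$ into intervals on which the $L^3L^6$-norms of $u_i^\flat$ and $u_i^\sharp$ are so small that the second term of~\eqref{EqGlue} can be absorbed into the left hand side of Lemma~\ref{LemmaStrip}\eqref{ItStripLin}. The number of intervals is bounded independently of $i$. We apply the lemma on one interval after the other, and we handle the cubic term by continuity. This gives $v_i[0]\to 0$ in $H^1\times L^2$ on $r\leq 5T_*$.

\pfstep{The cascade persists.} It follows that $u_i[0]-u_i^\sharp[0]\to 0$ in $H^1\times L^2$ on $r\leq 5T_*$. Both solutions are bounded in $L^\infty_tL^6_x$. We apply the energy estimate to their difference in the fixed region $\{0\leq t\leq 2T_*,\ t+r\leq 5T_*\}$, and use the Sobolev and Gr\"onwall inequalities. This shows that $(u_i-u_i^\sharp)(2T_*)\to 0$ in $L^2(\{r\leq r_1\})$.

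By~\eqref{EqCascade} and \eqref{EqDetect}, we conclude that $\|u_i(2T_*)\|_{H^{s_0}(\cU)}\geq M$ for large $i$. If $M>l$, then $\bu_i\in\mathcal V_l$ by time translation invariance. Since $n$ and $M$ can be taken arbitrarily large, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}\eqref{ItGeneric}]
Suppose that neither alternative holds for $\bu$. Then $\bu\in\mathcal Z\setminus\mathcal V_l$ for some $l$. By Proposition~\ref{PropGlue}, $\bu$ lies in $\ol{\mathcal V_l}\setminus\mathcal V_l$. This is the boundary of an open set, and hence is closed and nowhere dense. By Baire's theorem, the complement of the union of these sets over $l\in\N$ is a dense $G_\delta$ subset of $\cD$.
\end{proof}

\end{document}
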